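\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage{enumitem}
\usepackage{algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newfloat{algorithm}{thp}{lop}[section]
\floatname{algorithm}{Algorithm}

\newcommand{\V}{\mathbf V}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Pro-$\V$ closed subgroups of right-angled Artin groups]
{Prosolvable and pro-$\V$ Closed Subgroups of Right-Angled Artin Groups and Surface Groups}
\author{Claude}
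\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20E26; Secondary 20E18, 20F10, 20F36, 20F65}
\keywords{pro-$\V$ topology, prosolvable closure, right-angled Artin group, surface group, computability}

\begin{abstract}
Let $\V$ be an extension closed pseudovariety of finite groups involving at least two primes, such as the finite solvable groups. We prove that a convex cocompact subgroup $H$ of a right-angled Artin group is pro-$\V$ closed if and only if every permutation group induced on a finite set of cosets of $H$ lies in $\V$. The same criterion holds for quasiconvex subgroups in a finite-index subgroup of any hyperbolic virtually compact special group. For every decidable extension closed $\V$ we obtain an algorithm computing the pro-$\V$ closure of a finitely generated subgroup of a free group or of a closed orientable surface group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

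Let $\V$ be a {\it pseudovariety}, that is, a class of finite groups which contains the subgroups, quotients and finite products of its members. The quotients of a group $G$ that lie in $\V$ define its {\it pro-$\V$ topology}, and the closure $\Cl_\V(H)$ of a subgroup consists of the elements that these quotients cannot separate from $H$. We shall assume that $\V$ is closed under extensions. Then $\V$ is trivial, or is the class $\mathbf G_p$ of finite $p$-groups, or contains groups of two different prime orders. In the last case we call $\V$ {\it mixed}. Examples are the solvable groups, the groups of odd order, and the $\{p,q\}$-groups for primes $p\ne q$.

For the class of all finite groups much is known. Finitely generated subgroups of free groups are closed by Hall's theorem \cite{hall}. So are convex cocompact subgroups of right-angled Artin groups, by work of Haglund and Wise \cite{haglund,hw}, and this is the source of subgroup separability for closed hyperbolic $3$-manifolds \cite{agol}. These proofs complete partial permutations to permutations and give no control of the finite group that results.

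For smaller classes, work has concentrated on free groups. Ribes and Zalesskii \cite{rz} computed pro-$p$ closures, and Margolis, Sapir and Weil \cite{msw} computed pronilpotent ones; see \cite{msv1,msv2,cw} for the metabelian and supersolvable topologies. Dang and Wu \cite{dw} recently computed pro-$p$ closures in the fundamental group $\Gamma_g$ of a closed orientable surface of genus $g\ge2$. The prosolvable closure is listed as an open problem already for free groups \cite{ac,dv}. For groups of odd order, Herwig and Lascar \cite{hl} asked whether a finitely generated subgroup of a free group is closed as soon as it is closed under square roots. Special cases, for general sets of primes, are proved in \cite{hpsw,eg}.

The condition on roots has an analogue for any $\V$. Call $H\le G$ {\it $\V$-isolated} if every subgroup $K\le G$ with $[K:K\cap H]<\infty$ acts on the cosets of $K\cap H$ through a group in $\V$. Closed subgroups have this property. We show that for mixed $\V$ it is the only obstruction, in the generality of the theorem of Haglund and Wise.

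\begin{mainthm}
Let $\V$ be a mixed extension closed pseudovariety, and let $H$ be a convex cocompact subgroup of a right-angled Artin group $A$. Then $H$ is pro-$\V$ closed in $A$ if and only if it is $\V$-isolated. In that case the pro-$\V$ topology of $H$ is induced from $A$. If membership in $\V$ is decidable, there is an algorithm which, given a finite generating set of $H$, decides whether $H$ is closed.
\end{mainthm}

Two primes are needed, since $F_2$ has a finitely generated malnormal subgroup which is closed in no pro-$p$ topology \cite{hpsw}.

\begin{corollary}\label{cor:hyp}
Every hyperbolic virtually compact special group $G$ has a torsion-free subgroup $G_0$ of finite index with the following property. For every mixed extension closed $\V$, a quasiconvex subgroup of $G_0$ is pro-$\V$ closed in $G_0$ if and only if it is $\V$-isolated in $G_0$. If $G$ is free or $G=\Gamma_g$, one can take $G_0=G$.
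\end{corollary}

In particular, every malnormal quasiconvex subgroup of $G_0$ is separable in finite solvable $\{p,q\}$-groups, for any primes $p\neq q$. By \cite{agol} the corollary applies to all cocompactly cubulated hyperbolic groups, including the groups of closed hyperbolic $3$-manifolds. Some of these are perfect, so the passage to $G_0$ cannot be avoided.

\begin{corollary}\label{cor:compute}
Let $\V$ be an extension closed pseudovariety with decidable membership, and let $G$ be $\Gamma_g$ or a free group of finite rank. There is an algorithm which, given a finite generating set of $H\le G$, outputs a finite generating set of $\Cl_\V(H)$.
\end{corollary}

The case $\V=\mathbf G_p$ of this corollary is quoted from \cite{rz,dw}. The corollary does not extend to right-angled Artin groups, where the closure of a convex cocompact subgroup need not be finitely generated (Proposition~\ref{prop:notfg}).

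The proof of the main theorem has three stages. We first treat malnormal subgroups of free groups, by induction on the number of sheets of a graph immersion. In a suitable cover one sheet can be deleted, at the cost of merging the others over some widely spaced trees. The merging is then undone with a solvable permutation group in which the three sides of a transitive triangle lie in one orbit. This is the only use of the second prime. Next, an induction on the number of sheets that run in parallel gives the criterion for all immersions. Finally, in a right-angled Artin group we complete the generators to permutations in many small steps, each of which preserves both the commutation relations and $\V$-isolation.

Several tools are borrowed. The language of immersions is that of Stallings \cite{stallings}, and the reduction to dense subgroups follows \cite{rz,msw}. Homology covers are used much as in \cite{as}. Completing over a subspace and inducting on overlaps are familiar from Wise's work \cite{wise}, and an induction over sets of generators appears in \cite{abo}.

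Section~\ref{sec:prelim} fixes the language of colourings and cores. Section~\ref{sec:free} treats free groups. Section~\ref{sec:raag} proves the main theorem and Corollary~\ref{cor:hyp}, and Section~\ref{sec:algorithm} gives the closure algorithm.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, $\V$ is extension closed and contains the cyclic groups of two fixed prime orders $p\neq q$. Permutations act on the right.

\subsection{The pro-$\V$ topology}

The normal subgroups $N$ of $G$ with $G/N\in\V$ form a neighbourhood base at $1$ for the pro-$\V$ topology, so $\Cl_\V(H)=\bigcap_N HN$. The pro-$\V$ topology of $H$ is {\it induced from} $G$ if it equals the subspace topology.

By conjugating and passing to orbits, one sees that $H$ is $\V$-isolated if and only if every subgroup $K\le G$ acts on every finite $K$-invariant subset of $H\backslash G$ through a group in $\V$. For the trivial pseudovariety this says that $H$ is {\it root closed}: $g^n\in H$ with $n\geq1$ implies $g\in H$.

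\begin{lemma}\label{lem:necessary}
A pro-$\V$ closed subgroup is $\V$-isolated.
\end{lemma}
\begin{proof}
Let $K$ preserve a finite set $\Sigma\subseteq H\backslash G$. As $H$ is closed, $\Sigma$ injects into $HN\backslash G$ for some $N\trianglelefteq G$ with $G/N\in\V$. Then $K$ acts on $\Sigma$ through $KN/N$.
\end{proof}

\subsection{Immersions and colourings}

Graphs are finite and may be disconnected, and paths may cross edges in either direction. An {\it immersion} $Y\to X$ is a locally injective map of graphs. We write $Y_v$ for the fibre over a vertex $v$. Lifting a path $\gamma$ from $u$ to $v$ gives a partial bijection $x\mapsto x\gamma$ from $Y_u$ to $Y_v$. For a subgraph $U\subseteq X$ we write $Y|U$ for its preimage, and call the components of $Y|U$ the {\it $U$-pieces}. We say that $Y$ is {\it separated over $U$} if each $U$-piece injects into $X$, and then identify each piece with its image. For $U=X$ we just say {\it separated}.

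The {\it pair graph} $Y^{[2]}$ is $Y\times_XY$ with the diagonal removed. The graph $Y^{(k)}$ has as vertices the $k$-element subsets $\Sigma$ of the fibres, with an edge over $e$ from $\Sigma$ to $\Sigma e$ whenever $e$ is defined on all of $\Sigma$. Both graphs immerse in $X$.

\begin{definition}
The {\it holonomy group} $\Hol(\Sigma)$ of $\Sigma\subseteq Y_v$ consists of the permutations of $\Sigma$ induced by the closed paths at $v$ that map $\Sigma$ onto itself. We say that $Y$ has {\it holonomy in $\V$} if all these groups lie in $\V$.
\end{definition}

Sets in the same component of $Y^{(k)}$ have isomorphic holonomy groups.

A {\it $\V$-cover} is a surjective covering of graphs whose monodromy group over each component lies in $\V$. Since $\V$ is closed under wreath products, a composite of $\V$-covers is a $\V$-cover. To {\it pass to a $\V$-cover} $X'\to X$ means to replace $X$ by $X'$ and everything over $X$ by its pullback. This preserves separation.

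\begin{definition}
A {\it colouring} of $Y\to X$ consists of a group $S\in\V$ acting on a finite set $\Omega$, a map $c$ from the vertices of $Y$ to $\Omega$, and elements $g_e\in S$ for the directed edges of $X$, such that $c(xe)=c(x)g_e$ whenever $xe$ is defined. It is {\it faithful} if $c$ is injective on each fibre. The immersion is {\it extendible} if it has a faithful colouring.
\end{definition}

By taking disjoint unions of colour sets, extendibility can be checked on the components of $Y$.

\begin{lemma}\label{lem:basic}
Let $Y\to X$ be an immersion.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $Y$ is extendible if and only if it embeds over $X$ in a $\V$-cover, if and only if it becomes separated on passing to some $\V$-cover. Hence passing to a $\V$-cover does not affect extendibility.
\item If $Y|U\to U$ is extendible, then $Y$ becomes separated over $U$ on passing to some $\V$-cover of $X$.
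\item If $Z\to Y$ and $Y\to X$ are extendible, so is $Z\to X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $X$ and $Y$ connected. A colouring defines a map from $Y$ to a $\V$-cover with fibre $\Omega$. Conversely, a map to a $\V$-cover gives a colouring, by numbering the sheets along a spanning tree. A subgraph of a $\V$-cover becomes separated over a regular $\V$-cover that trivialises the given one.

Now suppose that the pullback $Y'\to X'$ is separated. We may take $X'$ connected and regular, with deck group $Q$. Let $C$ be a component of $Y'$ and $Q_C\le Q$ its stabiliser. The map
\begin{equation}\label{eq:descend}
Y=C/Q_C\longrightarrow X'/Q_C
\end{equation}
is an embedding in a $\V$-cover, because $C\to X'$ is injective and equivariant.

(2) Put $g_e=1$ for the edges outside $U$, and apply (1) to $Y|U\to X$.

(3) Pass to a $\V$-cover over which $Y$ is separated. A component of $Z$ then has a faithful colouring over a subgraph of $X$, and we put $g_e=1$ on the other edges.
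\end{proof}

An immersion of connected graphs is {\it dense} if its pullback to every connected $\V$-cover is connected. This property passes to connected $\V$-covers. Every colouring of a dense immersion is constant on each fibre, as one sees by trivialising the cover that it defines.

\begin{lemma}\label{lem:dense}
If $Y$ is connected and $Y\to X$ is not extendible, then it factors into immersions $Y\to X_0\to X$ with $Y\to X_0$ dense and not injective.
\end{lemma}
\begin{proof}
Among the maps over $X$ from $Y$ to $\V$-covers, choose one whose image $X_0$ has the most vertices. Then $Y\to X_0$ is onto and not injective. Suppose that $Y$ maps over $X_0$ to a connected $\V$-cover $Z$ of $X_0$. By Lemma~\ref{lem:basic}(3), $Z$ embeds in a $\V$-cover of $X$. By maximality the image of $Y$ in $Z$ maps isomorphically to $X_0$, so $Z=X_0$. Applied to \eqref{eq:descend} for a connected regular $\V$-cover $X'$ of $X_0$, this gives $Q_C=Q$. Thus $Y'$ is connected.
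\end{proof}

The {\it chain} $[\gamma]\in\Fp^{E(X)}$ of a path counts its signed crossings of each edge modulo $p$. Let $X^\sharp$ be the $\V$-cover with vertex set $V(X)\times\Fp^{E(X)}$ in which crossing $e$ adds $[e]$. Two paths in $X^\sharp$ with the same endpoints project to paths with the same chain.

\begin{lemma}\label{lem:chain}
If the endpoints of $\gamma$ and the support of $[\gamma]$ lie in a subgraph $U$, then the endpoints are joined by a path in $U$.
\end{lemma}
\begin{proof}
The coefficients of $\partial[\gamma]$ sum to zero on each component of $U$.
\end{proof}

\subsection{Cores}\label{sec:cores}

Let $\Delta$ be a finite simplicial graph. The right-angled Artin group $A=A(\Delta)$ is generated by the vertices of $\Delta$, subject to the relations that adjacent vertices commute. A {\it letter} is a generator or its inverse, and letters are adjacent if their generators are. The Cayley graph of $A$ is the $1$-skeleton of a CAT(0) cube complex, on which $A$ acts on the left. A subgroup $H$ is {\it convex cocompact} if it acts cocompactly on a convex subcomplex $\widetilde Y$ containing $1$. We call $Y=H\backslash\widetilde Y$ a {\it core} of $H$. Its vertices form a finite subset of $H\backslash A$. Cubical neighbourhoods of convex subcomplexes are convex, so every finite subset of $H\backslash A$ lies in a core. We refer to \cite{haglund,hw} for this and the other standard facts on cube complexes used below.

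\begin{definition}
A {\it $\Delta$-system} is a finite set with a partial permutation for each generator, satisfying the {\it square condition}: if $a,b$ are adjacent letters and $xa$, $xb$ are defined, then $xab$ and $xba$ are defined and equal.
\end{definition}

The $1$-skeleton of a core is a $\Delta$-system. Conversely, filling in the cubes of a connected based $\Delta$-system gives a local isometry to the Salvetti complex, and hence a core of the subgroup represented by the closed paths at the basepoint. We regard a $\Delta$-system as an immersion over a rose, so that its holonomy groups are defined.

\begin{proposition}\label{prop:core}
Let $\V$ be any pseudovariety and $Y$ any core of $H\le A$. Then $H$ is $\V$-isolated if and only if $Y$ has holonomy in $\V$.
\end{proposition}
\begin{proof}
A holonomy group is induced by a subgroup of $A$ on a finite subset of $H\backslash A$. This gives one direction.

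For the other, let $[K:K\cap H]<\infty$. There are finitely many translates $k\widetilde Y$ with $k\in K$, and $K$ permutes the finitely many hyperplanes that separate two of them. The stabiliser of a hyperplane is a retract of $A$. It is therefore root closed, because $A$ is bi-orderable \cite{dt} and so has unique roots. Hence $K$ preserves each of these hyperplanes, and also its sides, since $A$ preserves the directions of edges. As $K$ is transitive on the translates, there are no such hyperplanes. So the translates meet pairwise, and by Helly's theorem their intersection $C$ is nonempty. It is convex and $K$-invariant.

Choose a vertex $z\in C$ and put $\Sigma=\{Hkz:k\in K\}\subseteq Y$. For $k\in K$, a path in $C$ from $z$ to $kz$ reads a word that is defined on all of $\Sigma$ and sends $Hk'z$ to $Hk'kz$. Thus the group induced by $K$ on the cosets of $K\cap H$ embeds in $\Hol(\Sigma)$.
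\end{proof}

\section{Closed subgroups of free groups}\label{sec:free}

We prove that an immersion with holonomy in $\V$ is extendible (Theorem~\ref{thm:free}).

\subsection{A transitive triangle}

\begin{lemma}\label{lem:triangle}
Some $S\in\V$ acts on a finite set containing distinct points $\omega_0,\omega_1,\omega_2$ such that the ordered pairs $(\omega_1,\omega_0)$, $(\omega_2,\omega_0)$, $(\omega_2,\omega_1)$ lie in one $S$-orbit.
\end{lemma}
\begin{proof}
Let $\mu$ be the group of $p$th roots of unity over $\mathbb F_q$, and $\Bbbk=\mathbb F_q[\mu]$. Let $\mathcal M$ be the set of automorphisms
\[
M_{\alpha,\beta}(x,y)=(y,\alpha x+\beta y),\qquad \alpha,\beta\in\mu,
\]
of $\Bbbk^2$. Write $\mathcal M^n$ for the set of $n$-fold products, and let $d$ be the order of $M=M_{1,1}$. The sets $\mathcal M^{dm}$ increase with $m$, so for $m\geq m_0$ they equal a subgroup $J$, which is normalised by $M$. This subgroup contains the maps
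\[
M^{-1}\circ M_{\alpha,\beta}:(x,y)\longmapsto(\alpha x+(\beta-1)y,\ y).
\]
Since $\mu$ spans $\Bbbk$ additively, $J$ contains all the shears $(x,y)\mapsto(x+cy,y)$. Conjugation by $M$ gives the opposite shears. So $J\supseteq \mathrm{SL}_2(\Bbbk)$ is transitive on the nonzero vectors.

Let $n\geq dm_0$ be a power of $p$. Then $\mathcal M^n\supseteq JM^{n-dm_0}$ contains a map fixing $(1,0)$. Hence there are a nonzero $x\in \Bbbk^{\Z/n}$ and $\alpha_h,\beta_h\in\mu$ with $x_{h+2}=\alpha_hx_h+\beta_hx_{h+1}$ for all $h\in\Z/n$. Put $u=(\alpha_hx_h)_h$ and $v=(\beta_hx_{h+1})_h$. The vectors $u$, $v$, $u+v$ lie in the orbit of $x$ under the monomial $p$-group $P=\mu\wr\Z/n$. Take the affine group $S=\Bbbk^{\Z/n}\rtimes P$ and the points $0$, $u$, $u+v$.
\end{proof}

\subsection{Almost parallel sections}

The {\it $r$-neighbourhood} of a subgraph is the union of the paths of length at most $r$ that start in it. A family of subtrees is {\it $r$-sparse} if their $r$-neighbourhoods are pairwise disjoint trees. Such a family lifts to an $r$-sparse family in any cover.

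Let $\overline Y\to X$ be an arbitrary covering of degree $n$. A {\it labelling} identifies each fibre with $\{1,\dots,n\}$, so that each directed edge $e$ carries a permutation $\tau_e\in S_n$. The edge is {\it faulty} if $\tau_e\neq1$.

\begin{lemma}\label{lem:labels}
For every $r\ge1$, after passing to a $\V$-cover, there is a labelling whose faulty edges all lie in the trees of an $r$-sparse family.
\end{lemma}
\begin{proof}
Choose a power $k>n!$ of $p$ and a surjection of sets $\phi:\Z/k\to S_n$. Put $m=2k(2r+1)$. Free groups are residually $p$, so we may assume that $X$ has girth greater than $2(m+r)+1$. Start with any labelling.

Fix a subtree $T\subseteq X$ and distinct edges $e_t$ of $T$, indexed by $t\in\Z/k$. Let $X'\to X$ be a labelled $\V$-cover. We construct a labelled $\Z/k$-cover $X''\to X'$ such that lifts of nonfaulty edges are nonfaulty, and such that in each lift of $T$ some $e_t$ is nonfaulty.

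An edge $e$ of $X'$ from $u$ to $v$ will lift to edges from $(u,t)$ to $(v,t+a_e)$. The labelling at $(v,t)$ is that at $v$ followed by $\phi(t)$. The lift of $e$ at $(u,t)$ then carries
\[
\phi(t)^{-1}\,\tau_e\,\phi(t+a_e).
\]
Put $a_e=0$, except on the edges $e_t$ of those lifts of $T$ in which all the $e_t$ are faulty. This gives the first property. The lifts of $T$ are disjoint, so we can treat the exceptional ones separately. Choose a root in such a lift, direct its edges outwards, and consider the $e_t$ in order of distance from the root. On reaching $e=e_t$, let $b$ be the sum of the values already assigned between the root and $e$. Choose $a_e$ with $\phi(t+b+a_e)=\tau_e^{-1}\phi(t+b)$. Then $e_t$ is nonfaulty in the lift whose root has coordinate $t$, which gives the second property.

Apply this construction successively for all $T\subseteq X$ with at most $m$ edges and all choices of the $e_t$. In the resulting cover, no connected subgraph with at most $m$ edges contains $k$ faulty edges.

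Now regard each faulty edge as a cluster. Whenever two clusters are within distance $2r$, join them by a shortest path into one cluster. A cluster formed from $j$ faulty edges has at most $j(2r+1)-2r$ edges. Inductively $j<k$: joining two such clusters gives a connected subgraph with at most $m$ edges, which has fewer than $k$ faulty edges. The final clusters are more than $2r$ apart, and by the girth bound they form an $r$-sparse family.
\end{proof}

A {\it section} $s$ picks a point $s(v)\in\overline Y_v$ for each vertex $v$. It is {\it parallel} along an edge $e$ from $u$ to $v$ if $s(u)e=s(v)$.

\begin{lemma}\label{lem:section}
For every $r\geq1$, after passing to a $\V$-cover, there are a section $s$ and an $r$-sparse family such that $s$ is parallel along every edge outside its trees, and takes values in at most two sheets over each of them.
\end{lemma}
\begin{proof}
We first find a finite set $\Theta$, permutations $\pi_g$ of $\Theta$ for $g\in S_n$ generating a group in $\V$, and a map $\psi:\Theta\to\{1,\dots,n\}$ with
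\begin{equation}\label{eq:two}
\bigl|\{\psi(t\pi_g)g^{-1}:g\in S_n\}\bigr|\le2\qquad\text{for all }t\in\Theta.
\end{equation}
Apply Lemma~\ref{lem:labels} with $r=3$ to the tautological covering of degree $n$ of the rose with petals $S_n$. Let $\Theta$ be the vertex set of the resulting $\V$-cover, and $\pi_g$ the action of the petal $g$. Define a section by choosing one sheet over the $2$-neighbourhood of each tree, and the point labelled $1$ elsewhere. Let $\psi$ record its labels. The set in \eqref{eq:two} consists of the values of this section at the neighbours of $t$, transported to $t$. If $t$ is within distance $1$ of a tree, they all lie in the chosen sheet. Otherwise no edge at $t$ is faulty, and each value is $1$ or lies in the chosen sheet of the unique tree within distance $3$ of $t$. This proves \eqref{eq:two}.

Now apply Lemma~\ref{lem:labels} to $\overline Y\to X$ with the given $r$. Choose a root in each tree $D$ of the family, and for $v\in D$ let $g_v\in S_n$ be the transport in $D$ from the root to $v$. Form a $\V$-cover with vertex set $V(X)\times\Theta$ as follows. An edge of $D$ from $u$ to $v$ lifts to edges from $(u,t\pi_{g_u})$ to $(v,t\pi_{g_v})$, and edges outside the trees preserve the second coordinate. Let $s(v,t)$ be the point labelled $\psi(t)$. It is parallel outside the lifted trees, and by \eqref{eq:two} it uses at most two sheets over each of them.
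\end{proof}

\subsection{The malnormal case}

For an immersion of connected graphs, $Y^{[2]}$ is a forest exactly when $\pi_1Y$ is malnormal in $\pi_1X$.

\begin{proposition}\label{prop:malnormal}
If $Y^{[2]}$ is a forest, then $Y\to X$ is extendible.
\end{proposition}
\begin{proof}
Take a counterexample in which the largest size $n$ of a fibre is minimal. The reduction of Lemma~\ref{lem:dense} can only shrink the fibres and the pair graph, so we may assume that $Y\to X$ is dense and $n\geq2$. After passing to connected $\V$-covers, we shall find a colouring that is not constant on some fibre, which is a contradiction. Choose $\ell\geq1$ such that $Y^{[2]}$ has no reduced path of length $\ell$. This persists in covers.

\emph{Step 1: choosing a sheet.}
Add vertices and edges to $Y$ to obtain a covering $\overline Y\to X$ of degree $n$, and apply Lemma~\ref{lem:section} with $r=3\ell$. Let $D_0$ be one of the trees. Over its $3\ell$-neighbourhood $s$ takes values in two sheets, which we call {\it special}. Consider the subgraph of this neighbourhood over which both special sheets lie in $Y$. Its components have diameter less than $\ell$. On those that meet $D_0$, redefine $s$ to lie in the first special sheet.

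Call the $\ell$-neighbourhood $D$ of $D_0$ a {\it zone}, and let $D^+$ be the $\ell$-neighbourhood of $D$. The zones form a $2\ell$-sparse family, $s$ is parallel outside them, and
\begin{equation}\label{eq:switch}
\text{if $s$ is not parallel along $e$, then at most one special lift of $e$ lies in $Y$.}
\end{equation}
Call a vertex $x\in Y_v$ {\it white} if $x=s(v)$.

\emph{Step 2: an immersion with smaller fibres.}
Each $D^+$-piece embeds in the tree $D^+$. Call it {\it central} if it meets $D$. Call a vertex of $X$ {\it far} if it has distance at least $\ell$ from every zone. At most one central piece passes over a far vertex, since two would share a reduced path of length $\ell$.

Let $Y_0\subseteq Y$ be the subgraph induced on the vertices that are not white or lie over a zone. Form $\Lambda$ from $Y_0$ by identifying any two vertices, or two edges, that belong to central pieces and have the same image in $X$. Then $\Lambda\to X$ is an immersion. Indeed, vertices are identified only over vertices that are not far, and all edges at such identified vertices belong to central pieces. The fibres of $\Lambda$ have at most one point over the zones, and at most $n-1$ points elsewhere.

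A reduced path in $\Lambda^{[2]}$ that lies over far vertices is a reduced path in $Y^{[2]}$, so it has length less than $\ell$. A cycle in $\Lambda^{[2]}$ would therefore immerse in the $2\ell$-neighbourhood of a zone, which is a tree. So $\Lambda^{[2]}$ is a forest, and $\Lambda$ is extendible by the minimality of $n$. Pass to a connected $\V$-cover over which $\Lambda$ is separated.

\emph{Step 3: the colouring.}
A fibre of $Y$ with $n$ points contains a white vertex and a nonwhite vertex $x_0$. Let $R$ be the set of vertices of $Y_0$ that map to the same component of $\Lambda$ as $x_0$. Since $\Lambda$ is separated, $R$ has at most one point over each far vertex. With $S$ and $\omega_i$ as in Lemma~\ref{lem:triangle}, put
\[
c(x)=\begin{cases}
\omega_0,&\text{if $x$ is white or $x\notin R$},\\
\omega_1,&\text{if $x\in R$ is nonwhite and lies in a special sheet over some $D^+$},\\
\omega_2,&\text{otherwise}.
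\end{cases}
\]
This is not constant on the fibre of $x_0$. It remains to find $g_e\in S$ for each edge $e$ of $X$. Below, a lift of $e$ means a lift to $Y$.

Suppose that $e$ lies in no zone. A lift of $e$ is white at both ends or at neither. In the second case it lies in $Y_0$, so both its ends are in $R$ or neither is. Thus a lift has colour $\omega_0$ at both ends or at neither. If $e$ lies in some $D^+$, no lift changes colour and we take $g_e=1$. Otherwise both ends of $e$ are far, and at most one lift has colours other than $\omega_0$. Then $g_e$ exists because $(\omega_1,\omega_0)$ and $(\omega_2,\omega_0)$ lie in one orbit.

Suppose that $e$ lies in a zone. Its lifts are all identified in $\Lambda$, so their endpoints are all in $R$ or all outside $R$. If they are outside, or if $s$ is parallel along $e$, take $g_e=1$. In the remaining case the nonspecial lifts have colour $\omega_2$ at both ends. By \eqref{eq:switch} there is at most one other lift, and its ends have colours $\omega_0$ and $\omega_1$. Then $g_e$ exists because $(\omega_2,\omega_0)$ and $(\omega_2,\omega_1)$ lie in one orbit.
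\end{proof}

\subsection{Gluing}

\begin{proposition}\label{prop:glue}
Let $E_1,E_2$ be disjoint sets of edges of $X$, and let $U_i$ be $X$ with the edges of $E_i$ deleted. Suppose that $Y|U_1$ and $Y|U_2$ are extendible, and that no component of $Y^{[2]}$ has edges over both $E_1$ and $E_2$. Then $Y$ is extendible.
\end{proposition}
\begin{proof}
The hypotheses persist in $\V$-covers. So we may assume that $Y$ is separated over $U_1$ and $U_2$, and hence over $W=U_1\cap U_2$.

\emph{Step 1: completing over $W$.}
For a connected subgraph $C$ of a graph $Z$, consider the cover of $Z$ with group $\Fp^{E(Z)\setminus E(C)}$ that counts crossings of the edges outside $C$. Let $Z[C]$ be its component containing $C=C\times\{0\}$. Form an immersion $Y^+\to X$ by attaching $W[C]$ to $Y$ along $C$, for every $W$-piece $C$. We claim that $Y^+$ satisfies the hypotheses.

Let $U=U_i$. A $U$-piece of $Y^+$ has the form $B^+=B\cup\bigcup_CW[C]$, where $B$ is a $U$-piece of $Y$ and $C$ runs over the components of $B\cap W$. Forgetting the coordinates in $E(B)$ gives an immersion $B^+\to U[B]$. It maps $W[C]$ by a $\V$-cover onto a component $W_C$ of $U[B]|W$. By Lemma~\ref{lem:chain}, $W_C\cap B=C$. So the $W_C$ are disjoint, and two vertices with the same image in $U[B]$ lie in the same $W[C]$.

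Fix $C$ and extend a spanning tree of $C$ to one of $W_C$. Number the sheets of $W[C]\to W_C$ along this tree, so that $C$ receives the number $1$. Colour $W[C]$ by these numbers and the rest of $B^+$ by $1$, and put $g_e=1$ outside $W_C$. This is a colouring of $B^+\to U[B]$. The product of these colourings over all $C$ is faithful, so $Y^+|U$ is extendible by Lemma~\ref{lem:basic}(3).

The edges of $(Y^+)^{[2]}$ over $E_1\cup E_2$ belong to $Y^{[2]}$. Consider a path in $(Y^+)^{[2]}$ over $W$ with both endpoints in $Y^{[2]}$. Its two coordinates run in some $W[C]$ and $W[C']$, with endpoints in $C$ and $C'$. The chain of its projection is therefore supported in $C\cap C'$. By Lemma~\ref{lem:chain} its endpoints are joined in $Y^{[2]}$. So distinct components of $Y^{[2]}$ remain distinct in $(Y^+)^{[2]}$, and the claim follows.

\emph{Step 2: collapsing $W$.}
Replace $Y$ by $Y^+$, and pass again to a $\V$-cover in which $Y$ is separated over $U_1$ and $U_2$. Every $W$-piece now maps isomorphically onto a component of $W$. Collapse all these pieces and components to points. The result is an immersion which is separated over $U_1$ and $U_2$ and satisfies the hypotheses, and a faithful colouring of it gives one of $Y$. So we may assume that $E_1\cup E_2$ is the set of all edges.

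\emph{Step 3: two homology covers.}
Put $X_0=X$, $X_1=X_0^\sharp$ and $X_2=X_1^\sharp$. Let $x\neq y$ lie in the fibre over a vertex $v_2\in X_2$, and let $v_0\in X_0$ be its image. For $U=U_1$ or $U=U_2$, the image of $(x,y)$ in $Y^{[2]}$ is on no edge over $U$. Let $B_j,C_j\subseteq X_j$ be the $U$-pieces through the images of $x$ and $y$. Then $v_0$ is an isolated vertex of $B_0\cap C_0$.

A vertex of $B_1\cap C_1$ is joined to the image of $v_2$ both in $B_1$ and in $C_1$. The two paths have the same chain in $X_0$, so by Lemma~\ref{lem:chain} this vertex lies over $v_0$. Hence $B_1\cap C_1$ has no edges. In the same way, a vertex of $B_2\cap C_2$ is joined to $v_2$ by a path whose chain in $X_1$ is supported in $B_1\cap C_1$, and so is zero. Thus $B_2\cap C_2=\{v_2\}$.

Pass to $X_2$. For any distinct $x,y$ in a fibre there is now an $i$ such that their $U_i$-pieces have only one vertex of $X$ in common.

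\emph{Step 4: the dual immersion.}
Let $X^*$ be the bipartite graph with a vertex for each component of $U_1$ and for each component of $U_2$, and with an edge for each $v\in V(X)$, joining the two components that contain $v$. Define $Y^*$ in the same way from the pieces of $Y$. The map $Y^*\to X^*$ is an immersion because the pieces inject. By Step~3, every edge of its pair graph has an endpoint of valence one. So this pair graph is a forest, and Proposition~\ref{prop:malnormal} gives a faithful colouring of $Y^*$.

Let $g_v$ be the element assigned to the edge $v$ of $X^*$, directed from $U_1$ to $U_2$. Give each vertex of $Y$ the colour of its $U_1$-piece. Assign $1$ to the edges of $U_1$, and $g_ug_v^{-1}$ to an edge of $U_2$ from $u$ to $v$. This is a faithful colouring of $Y$.
\end{proof}

\subsection{The holonomy criterion}

\begin{lemma}\label{lem:union}
Let $Y$ be separated over subgraphs $B$ and $C$ of $X$. Let $B',C'$ be connected subgraphs of $X^\sharp$ mapping into $B,C$ respectively. Then the pullback $Y^\sharp$ is separated over $B'\cup C'$.
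\end{lemma}
\begin{proof}
Suppose that a path in $Y^\sharp|(B'\cup C')$ joins distinct points of one fibre, say over a vertex of $B'$. Cut it into subpaths over $B'$ and subpaths over $C'$ with endpoints over $B'$. A subpath of the second kind maps into a $C$-piece $P\subseteq X$ of $Y$. As $B'$ is connected, its chain in $X$ is also the chain of a path in $B$. By Lemma~\ref{lem:chain}, the images of its endpoints are joined in $P\cap B$. So two distinct points of a fibre of $Y$ lie in one $B$-piece, a contradiction.
\end{proof}

\begin{proposition}\label{prop:pairs}
If $Y^{[2]}\to X$ is extendible, then so is $Y\to X$.
\end{proposition}
\begin{proof}
We may assume that $Y^{[2]}$ is separated. Call the images of its components {\it overlaps}. Then $Y$ is separated over each overlap $P$. Indeed, suppose that a closed path $\gamma$ in $P$ at $v$ sends $z$ to $z'\ne z$, and let $(x,y)$ be the vertex over $v$ of the component defining $P$. Then $\gamma$ fixes $x$, so $z\neq x$, and $\gamma$ joins $(x,z)$ to $(x,z')$ in $Y^{[2]}$. This contradicts separation.

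Let $m$ bound the size of the fibres of $Y^{[2]}$, and put $X_0=X$ and $X_{j+1}=X_j^\sharp$. Let $P_1,\dots,P_k$ be the overlaps through a vertex of $X_m$, so that $k\le m$. By Lemma~\ref{lem:union} and induction on $j$, the pullback of $Y$ to $X_j$ is separated over the image of the connected graph $P_1\cup\dots\cup P_j$. Pass to $X_m$. For every vertex $v$, the immersion $Y$ is now separated over the union $B_v$ of the overlaps through $v$.

We show that $Y|U$ is extendible for each spanning subgraph $U$, by induction on its number of edges. If no edge of $U$ lies in an overlap, apply Proposition~\ref{prop:malnormal}. If two distinct edges $e_1,e_2$ of $U$ lie in no common overlap, apply Proposition~\ref{prop:glue} to $Y|U$ with $E_i=\{e_i\}$. In the remaining case all edges of $U$ lie in $B_v$, where $v$ is an endpoint of any one of them. Then $Y$ is separated over $U$.
\end{proof}

\begin{theorem}\label{thm:free}
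An immersion $Y\to X$ with holonomy in $\V$ is extendible.
\end{theorem}
\begin{proof}
We show by descending induction on $k\geq1$ that $Y^{(k)}$ is extendible. It is empty for large $k$. The map $(\Sigma,\Sigma')\mapsto\Sigma\cup\Sigma'$ makes each component of the pair graph of $Y^{(k)}$ a covering of a component of some $Y^{(m)}$ with $m>k$. Its monodromy group is a quotient of $\Hol(\Sigma\cup\Sigma')$, so it is a $\V$-cover. By induction and Lemma~\ref{lem:basic}(3), the pair graph of $Y^{(k)}$ is extendible. By Proposition~\ref{prop:pairs}, so is $Y^{(k)}$. Finally $Y^{(1)}=Y$.
\end{proof}

\section{Closed subgroups of right-angled Artin groups}\label{sec:raag}

Applied to a $\Delta$-system, Theorem~\ref{thm:free} gives permutations that generate a group in $\V$, but adjacent generators need not commute. We shall instead apply it many times, each time to a set of pairwise nonadjacent generators.

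\subsection{Completions without new coincidences}

Let $Z$ be a finite set with partial permutations indexed by a finite set $T$. Let $F$ be the free group on $T$, and $N\trianglelefteq F$. Let $\widehat Z$ be the quotient of $Z\times F/N$ by the equivalence relation
\[
(xw,g)\sim(x,wg)\qquad\text{whenever the word $w$ is defined at $x$}.
\]
The group $F$ acts on $\widehat Z$ by right multiplication in the second coordinate.

\begin{lemma}\label{lem:generic}
If $Z$ has holonomy in $\V$, one can choose $N$ with $F/N\in\V$ so that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $x\mapsto(x,1)$ embeds $Z$ in $\widehat Z$, and the action of $F$ extends the given partial permutations;
\item if $v\in F$ maps a subset $\Sigma\subseteq Z$ into $Z$, then some word is defined on $\Sigma$ in $Z$ and agrees there with $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:free}, $Z$ is separated over some connected regular $\V$-cover $(X,o)$ of the rose. Let $N$ be the kernel of $\pi_1(X,o)\to H_1(X;\Fp)$. It is normal in $F$, with quotient in $\V$. By separation, a word representing an element of $N$ fixes every point at which it is defined. This gives (1).

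In (2), each $x\in\Sigma$ has a word $w_x$, congruent to $v$ modulo $N$, with $xw_x=xv$ defined in $Z$. The paths in $X$ that read the $w_x$ from $o$ have a common endpoint $o'$ and a common chain. The path reading $w_x$ lies in the piece $B_x\subseteq X$ through $(x,o)$. By Lemma~\ref{lem:chain}, a path in $\bigcap_xB_x$ joins $o$ to $o'$. The word that it reads is defined on $\Sigma$, and it agrees with $v$ because the pieces inject.
\end{proof}

\subsection{Completing a $\Delta$-system}

\begin{proposition}\label{prop:independent}
Let $Y$ be a $\Delta$-system with holonomy in $\V$, and $D$ a set of pairwise nonadjacent generators. Then $Y$ extends to a $\Delta$-system with holonomy in $\V$ on which every element of $D$ is a permutation.
\end{proposition}
\begin{proof}
We enlarge $Y$ in stages, one for each nonempty $T\subseteq D$, in order of nondecreasing size. The points of $Y$ have {\it type} $\varnothing$, and those added at stage $T$ have type $T$. For $U\subseteq D$, the $U$-pieces are the components for the letters of $U$. We call such a piece {\it rooted} if it meets $Y$. We maintain the following properties, which hold at the start.
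\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $U\subseteq D$, a point lies in a rooted $U$-piece if and only if its type is contained in $U$.
\item If stage $U$ has been performed, all letters of $U$ are defined at all points of type contained in $U$.
\item If a letter $b$ outside $D^{\pm1}$ is defined at a point of type $U$, then $b$ is adjacent to every element of $U$, and the image has type $U$.
\item The square condition holds, and the holonomy is in $\V$.
\end{enumerate}
After the last stage, (b) for $U=D$ and (d) give the proposition.

\emph{Stage $T$.} Let $Z$ be the current system, and let $L$ be the set of generators adjacent to every element of $T$. It is disjoint from $D$. Form $\widehat Z$ from $Z$ and the generators $T$ as in Lemma~\ref{lem:generic}. By the square condition, a letter $b$ of $L$ is defined on all or none of each $T$-piece, and in the first case maps it isomorphically onto a $T$-piece. Hence
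\[
(x,g)b=(xb,g)
\]
is a well-defined partial permutation of $\widehat Z$. It commutes with $F$, and its restriction to $Z$ is exactly the given partial permutation. The square condition holds in $\widehat Z$ for the letters of $T\cup L$.

The subset $YF\subseteq\widehat Z$ is invariant under $F$, and by (c) under the letters of $L$. It meets $Z$ in the union of the rooted $T$-pieces. Put $Z^+=Z\cup YF$. The letters of $T\cup L$ act on $YF$ as in $\widehat Z$, and nothing else is added.

Suppose that a letter $a$ is newly defined at a point $x\in Z$ of type $U$. Then $a=t^{\pm1}$ for some $t\in T$, and $U\subseteq T$ by (a). All nonempty proper subsets of $T$ have been treated, so (b) forces
\begin{equation}\label{eq:new}
U\cup\{t\}=T.
\end{equation}
Consequently, if $U'\not\supseteq T$, the rooted $U'$-pieces are unchanged, as is the set of points of type contained in $U'$. If $U'\supseteq T$, the rooted $U'$-pieces gain exactly the new points. This proves (a) and (b) for $Z^+$, and (c) is clear.

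\emph{The square condition.} Let adjacent letters $a,b$ be defined at $x\in Z^+$. If $x$ is new, both are letters of $T\cup L$, and the square exists in $YF$. If both were already defined at $x$ in $Z$, the square exists in $Z$. Otherwise $x\in Z$ has some type $U$ and, say, $a=t^{\pm1}$ is newly defined. Being adjacent to $t$, the letter $b$ is outside $D^{\pm1}$. By (c) it is adjacent to all of $U$, and so by \eqref{eq:new} it is a letter of $L$. Again the square exists in $YF$.

\emph{The holonomy.} Let $\Sigma\subseteq Z^+$ have $k$ elements, and consider its component in $(Z^+)^{(k)}$.

Suppose first that this component has an edge labelled outside $T\cup L$. Such an edge belongs to $Z^{(k)}$, so we may assume $\Sigma\subseteq Z$. The edges of this kind cut any closed path at $\Sigma$ into segments that read words in $T\cup L$ and join subsets of $Z$. On $\widehat Z$, such a word acts as $uv$, where $u$ is a word in $L$ and $v\in F$. The word $u$ moves the initial subset within $Z$. By Lemma~\ref{lem:generic}(2), $v$ can then be replaced by a word defined in $Z$ with the same effect. So $\Hol(\Sigma)$ is the same in $Z^+$ as in $Z$, and lies in $\V$.

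Suppose now that all edges of the component are labelled in $T\cup L$. Put $\overline\Sigma=\Sigma F\subseteq\widehat Z$. Let $G_1\in\V$ be the group induced on $\overline\Sigma$ by $F$, and let $G_2$ be the group induced by the words in $L$ that map $\overline\Sigma$ onto itself. These groups commute. Each $F$-orbit meets $Z$, so $G_2$ acts faithfully on $\overline\Sigma\cap Z$. It therefore embeds in a holonomy group of $Z$, and $G_1G_2\in\V$. If a word $uv$ as above maps $\Sigma$ onto itself, then $u$ maps $\overline\Sigma$ onto itself. So $\Hol(\Sigma)$ is a quotient of a subgroup of $G_1G_2$, and lies in $\V$.
\end{proof}

\begin{theorem}\label{thm:raag}
Every $\Delta$-system with holonomy in $\V$ extends to an action of $A(\Delta)$ on a finite set through a group in $\V$.
\end{theorem}
\begin{proof}
We induct on the chromatic number of $\Delta$, the empty graph being trivial. Let $D$ be a colour class of an optimal vertex colouring. By Proposition~\ref{prop:independent} we may assume that $D$ acts on the given system $Y$ by permutations. They generate a group $Q\le\Hol(Y)$, so $Q\in\V$. For a generator $b\notin D$, let $Q_b\le Q$ be generated by the neighbours of $b$ in $D$. By the square condition, $Q_b$ commutes with the partial permutation $b$.

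Let $\Delta'$ have the vertices $(b,Q_bg)$ with $b\notin D$ and $g\in Q$. Join $(b,Q_bg)$ to $(b',Q_{b'}g)$ whenever $b$ and $b'$ are adjacent. The projection $\Delta'\to\Delta\setminus D$ shows that $\Delta'$ has smaller chromatic number. Let $(b,Q_bg)$ act on $Y$ as $g^{-1}bg$. This makes $Y$ a $\Delta'$-system whose holonomy groups are subgroups of the original ones. By induction it extends to an action of $A(\Delta')$ on a finite set $\Omega$ through a group $S\in\V$.

On the set of maps $f:Q\to\Omega$ define
\[
(f\cdot d)(g)=f(dg)\quad(d\in D),\qquad
(f\cdot b)(g)=f(g)\cdot(b,Q_bg)\quad(b\notin D).
\]
Adjacent generators outside $D$ commute by the definition of $\Delta'$. If $d\in D$ is adjacent to $b$, they commute because $Q_bdg=Q_bg$. So $A(\Delta)$ acts, through a subgroup of $S\wr Q\in\V$. The injection $y\mapsto f_y$ given by $f_y(g)=yg$ satisfies $f_y\cdot a=f_{ya}$ whenever $ya$ is defined.
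\end{proof}

\begin{proof}[Proof of the main theorem]
Closed subgroups are $\V$-isolated by Lemma~\ref{lem:necessary}. Let $H$ be $\V$-isolated and $g\notin H$. Choose a core containing a path from $H$ to $Hg$ that reads a word for $g$. By Proposition~\ref{prop:core} and Theorem~\ref{thm:raag}, it extends to an action of $A$ through a group in $\V$. In this action $H$ fixes the basepoint and $g$ does not. Hence $H$ is closed.

Now let $H_1\trianglelefteq H$ with $H/H_1\in\V$. Then $H_1$ is convex cocompact. If $[K:K\cap H_1]<\infty$, the group induced by $K$ on the cosets of $K\cap H_1$ embeds in the wreath product of $H/H_1$ by the group induced on the cosets of $K\cap H$. So $H_1$ is $\V$-isolated, and hence closed in $A$. Having finite index in $H$, it is open in the subspace topology. Thus the topology of $H$ is induced from $A$.

Finally, suppose that generators of $H$ are given. Enumerate the connected based $\Delta$-systems, and search in parallel for words showing that the corresponding subgroup equals $H$. This finds a core $Y$. The letters generate a finite monoid of partial permutations of $Y$, from which the holonomy groups can be read. By Proposition~\ref{prop:core}, $H$ is closed exactly when they all lie in $\V$.
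\end{proof}

\subsection{Special groups and surface groups}

A group is {\it compact special} if it is isomorphic to a convex cocompact subgroup of a right-angled Artin group; compare \cite{hw}. To transfer the main theorem we need this subgroup to be root closed. Suppose that the vertices of a core embed in a torsion-free abelian group so that each generator acts by a restriction of a translation. Then all holonomy groups are trivial, and the subgroup is root closed by Proposition~\ref{prop:core}.

\begin{lemma}\label{lem:rootclosed}
The following are isomorphic to root closed convex cocompact subgroups of right-angled Artin groups:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item free groups of finite rank, and the groups $\Gamma_g$;
\item some finite-index subgroup of any compact special group.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A free group is itself a right-angled Artin group. For $\Gamma_g$ we use an embedding of the kind constructed in \cite{crispwiest}. Let $\Delta$ be a cycle with vertices $c_1,\dots,c_{2g+2}$, and let $Y=\{0,1\}^2\subseteq\Z^2$. Let $c_i$ act, where possible, by adding $(1,0)$ for odd $i$ and $(0,1)$ for even $i$. This is a $\Delta$-system of partial translations. Its square complex has $4$ vertices, $4g+4$ edges and $2g+2$ squares, and each vertex link is a copy of $\Delta$. It is therefore a closed surface of Euler characteristic $2-2g$. Giving consecutive squares opposite orientations in the plane orients it.

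(2) Let $G\le A(\Delta)$ have core $Y$. Extend $Y$ to an action of $A(\Delta)$ through a finite group $S$, by Theorem~\ref{thm:raag} for the class of all finite groups. Let $N$ be the intersection of the kernels of all homomorphisms $A(\Delta)\to S$, and put $Q=A(\Delta)/N$. The cover $Y_0\to Y$ corresponding to $G\cap N$ is a core whose vertices inject into $Q$.

For a generator $a$, let $Q_a\le Q$ be generated by its neighbours, and $Q^a\le Q$ by all generators other than $a$. Relabel the edge of $Y_0$ from $g$ to $ga$ by $(a,gQ_a)$. Declare $(a,gQ_a)$ and $(b,gQ_b)$ adjacent whenever $a$ and $b$ are. Opposite sides of a square have the same new label, and two edges at a vertex span a square exactly when their new labels are adjacent. So the same complex $Y_0$ is a core over a new graph $\Delta'$.

Since $N$ is fully invariant, the retraction killing $a$ descends to $Q$, where it fixes $Q^a$. The composite of all these retractions is trivial, so $\bigcap_aQ^a=1$. Hence $g\mapsto(gQ^a)_a$ embeds $Q$ in $\bigoplus_a\Z[Q/Q^a]$. Crossing the edge from $g$ to $ga$ adds $gaQ^a-gQ^a$ in the summand $a$, and this depends only on the label $(a,gQ_a)$. Thus the generators of $A(\Delta')$ act on $Y_0$ by partial translations.
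\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
By Lemma~\ref{lem:rootclosed}, we may take $G_0$ root closed and convex cocompact in a right-angled Artin group $A$. When a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex, every quasiconvex subgroup acts cocompactly on a convex subcomplex containing any given vertex \cite{haglund,sw}. So a quasiconvex $H\le G_0$ is convex cocompact in $A$. If $K\le A$ and $[K:K\cap H]<\infty$, then $K\le G_0$ because $G_0$ is root closed. Hence if $H$ is $\V$-isolated in $G_0$, it is $\V$-isolated in $A$. It is then closed in $A$, and therefore in $G_0$. The converse is Lemma~\ref{lem:necessary}.
\end{proof}

\section{Computing the pro-$\V$ closure}\label{sec:algorithm}

\subsection{The algorithm}

Let $G$ be $\Gamma_g$ or a free group of finite rank. For trivial $\V$ every closure is $G$, and for $\V=\mathbf G_p$ closures are computed in \cite{rz,dw}. Corollary~\ref{cor:compute} therefore follows from the algorithm below, in which $\V$ is mixed and has decidable membership.

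\begin{algorithm}[H]
\small
\caption{The pro-$\V$ closure of a finitely generated subgroup}\label{alg:main}
\begin{algorithmic}
\Require Words in the standard generators of $G$ that generate $H$.
\Ensure Words in the same generators that generate $\Cl_\V(H)$.
\Statex \textbf{Preprocessing.} Embed $G$ in $A$ as in Lemma~\ref{lem:rootclosed}(1). Set $H_0:=H$ and $i:=0$.
\State (1) Find a core of $H_i$ and compute its holonomy groups.
\State (2) If they all lie in $\V$, write the generators of $H_i$ in those of $G$, output them and stop.
\State (3) Otherwise choose $\Sigma$ with $\Hol(\Sigma)\notin\V$. Let $R\neq1$ be the smallest normal subgroup of $\Hol(\Sigma)$ with quotient in $\V$. Choose words $w_1,\dots,w_m$ inducing generators of $R$, and a point $H_iz\in\Sigma$ moved by $R$.
\State (4) Set $K_i:=\langle zw_1z^{-1},\dots,zw_mz^{-1}\rangle$ and $H_{i+1}:=\langle H_i,K_i\rangle$. Increase $i$ by one and return to (1).
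\end{algorithmic}
\end{algorithm}

\begin{theorem}
Algorithm~\ref{alg:main} halts, and its output generates $\Cl_\V(H)$.
\end{theorem}
\begin{proof}
The orbit of the coset $H_i$ under $K_i$ is finite and has more than one point. Since $G$ is root closed in $A$, we obtain inductively $H_i<H_{i+1}\le G$. As $\V$ is extension closed, $R$ has no nontrivial quotient in $\V$. The kernel of the action of $K_i$ on this orbit therefore maps onto every quotient of $K_i$ that lies in $\V$, and this kernel is contained in $H_i$. So $H_i$ maps onto every quotient of $H_{i+1}$ in $\V$. By induction,
\begin{equation}\label{eq:onto}
\text{$H$ maps onto every quotient of $H_i$ that lies in $\V$.}
\end{equation}

{\bf Termination.}
Finitely generated subgroups of $G$ are quasiconvex. So each $H_i$ has a core, which is found as in the proof of the main theorem. The group $H_i$ is free or a closed orientable surface group, so its rank is $\dim H_1(H_i;\Fp)$. By \eqref{eq:onto} this is at most the rank of $H$. The group $G$ is a limit group, and in a limit group every ascending chain of subgroups of bounded rank is eventually constant \cite{shusterman}. Hence the algorithm stops.

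{\bf Correctness.}
By \eqref{eq:onto}, $H\le H_i\le\Cl_\V(H)$ for all $i$. The last $H_i$ is closed in $A$ by Proposition~\ref{prop:core} and the main theorem, and hence closed in $G$. So it equals $\Cl_\V(H)$.
\end{proof}

\subsection{A closure that is not finitely generated}

\begin{proposition}\label{prop:notfg}
Let $\V$ be a nontrivial extension closed pseudovariety, not necessarily mixed, other than the class of all finite groups. Then some right-angled Artin group has a convex cocompact subgroup whose pro-$\V$ closure is not finitely generated.
\end{proposition}
\begin{proof}
Let $\Z/p\in\V$, and put $m=p+1$ and $n=2p+1$. The finite quotients of $P=\langle a,b\mid b^{-1}a^mb=a^n\rangle$ factor through $\overline P=\Z[1/mn]\rtimes\Z$. The group $\overline P$ is residually $p$, because $n/m\equiv1\pmod p$, and it is not finitely presented \cite{bs}. Let $M\le F_2\times F_2$ be Mihailova's fibre product of two copies of $F_2\to P$. Such a fibre product is finitely generated exactly when the common quotient is finitely presented. The closure of $M$ is the fibre product over $\overline P$. So $M$ is finitely generated and $\Cl_\V(M)$ is not.

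Let $S$ be a large direct power of a finite simple group outside $\V$, with nonidentity elements $s_1,\dots,s_k$. Choose distinct nonidentity elements $h_1,\dots,h_k$ generating $M$. Put $A=(F_2\times F_2)*F(t_1,\dots,t_k)$, and let $K$ be the kernel of the map $F(t_1,\dots,t_k)\to S$ sending $t_i$ to $s_i$. Let $H=\langle K,t_1h_1,\dots,t_kh_k\rangle$. Glue the Cayley graph of $S$ to the convex hull of $\{1,h_1^{-1},\dots,h_k^{-1}\}$ in the cube complex of $F_2\times F_2$, identifying $1$ with $1$ and $s_i$ with $h_i^{-1}$. The result is a core of $H$, so $H$ is convex cocompact.

Since $S$ has no nontrivial quotient in $\V$, the closure of $K$ contains every $t_i$. So $\Cl_\V(H)$ contains $M$, and hence $\Cl_\V(M)$. The retraction $A\to F_2\times F_2$ killing the $t_i$ maps $H$ into $M$, so it maps $\Cl_\V(H)$ onto $\Cl_\V(M)$. Thus $\Cl_\V(H)$ is not finitely generated.
\end{proof}

\end{document}
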